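# Uniqueness of integrable entropy solutions of scalar conservation laws with an arbitrary continuous flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy problem for $\partial_tu+\operatorname{div}F(u)=0$ in $\mathbb R^d$ has exactly one entropy solution for every continuous flux $F$ and every initial datum in $L^1\cap L^\infty$. No modulus of continuity or monotonicity is assumed. The uniqueness extends to fluxes with jumps and to one-sided Lipschitz sources, provided the flux has no jump at $0$. For $d\ge2$ it fails if $L^1$ is replaced by any $L^p$ with $p>1$.

## 1. Introduction

Let $F:\mathbb R\to\mathbb R^d$ be continuous. An *entropy solution* of
$$\partial_tu+\operatorname{div}F(u)=0,\qquad u(0)=u_0,\tag{1.1}$$
is a function $u\in L^\infty((0,T)\times\mathbb R^d)$ that attains $u_0$ in $L^1_{loc}$ and satisfies
$$\partial_t|u-c|+\operatorname{div}\big[\operatorname{sgn}(u-c)(F(u)-F(c))\big]\le0\qquad\text{for all }c\in\mathbb R.$$
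Kruzhkov [11] proved existence and uniqueness for locally Lipschitz $F$. For continuous $F$, solutions still exist. There is a largest and a smallest one, and both depend monotonically on $u_0$ [1, 15]. But the speed of propagation may be infinite, so information may arrive from infinity.

### Previous results

* Uniqueness holds if the moduli of continuity $\omega_i$ of the components of $F$ satisfy $\liminf_{r\to0}r^{1-d}\prod_i\omega_i(r)<\infty$ (Kruzhkov–Panov [12, 13], Bénilan–Kruzhkov [3]). For integrable data, Hölder continuity at $0$ with exponent $(d-1)/d$ suffices; see Bénilan [2] and Szepessy [17].
* Uniqueness can fail for bounded data when $d\ge2$ [12, 13].
* Uniqueness holds for integrable data if $d-1$ components of $F$ are monotone (Andreianov–Bénilan–Kruzhkov [1]). It also holds for data periodic in $d-1$ directions (Panov [15]).
* Bulíček, Gwiazda, Málek and Świerczewska-Gwiazda [6] treated fluxes with jumps, and [7] added discontinuous one-sided Lipschitz sources. Both papers require the Hölder condition at $0$.

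Uniqueness for integrable data and a general continuous flux is the problem left open in [1]. To our knowledge it has remained open in every dimension $d\ge2$. We solve it.

### New results

**Theorem 1.** *Let $d\ge1$ and let $F$ be continuous. For every $u_0\in L^1\cap L^\infty(\mathbb R^d)$, problem (1.1) has exactly one entropy solution. Any two such solutions satisfy*
$$\int(u-\tilde u)_+(t)\,dx\le\int(u_0-\tilde u_0)_+\,dx\qquad\text{for a.e. }t.$$

We prove the estimate in the setting of [7], where discontinuous fluxes and sources are parametrized by $u=U(v)$:
$$\partial_tU(v)+\operatorname{div}\mathbf A(v)=a(v).\tag{1.2}$$
Here $U:\mathbb R\to\mathbb R$ is Lipschitz, nondecreasing and onto, and $\mathbf A,a$ are continuous. For some $L\ge0$,
$$U(0)=a(0)=0,\qquad a(s)-a(r)\le L\,(U(s)-U(r))\quad\text{for }s\ge r.$$
Put $\operatorname{sgn}_+=1_{(0,\infty)}$ and $\operatorname{sgn}_-=-1_{(-\infty,0)}$. A bounded $v$ is an entropy solution with datum $u_0$ if, for all $c\in\mathbb R$,
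$$\partial_t(U(v)-U(c))_\pm+\operatorname{div}\big[\operatorname{sgn}_\pm(v-c)(\mathbf A(v)-\mathbf A(c))\big]\le\operatorname{sgn}_\pm(v-c)\,a(v)\tag{1.3}$$
weakly on $[0,T)\times\mathbb R^d$, with initial values $(u_0-U(c))_\pm$.

**Theorem 2.** *Suppose that $\mathbf A$ is constant on $U^{-1}(0)$. Let $v,\tilde v$ be entropy solutions of (1.2) with data $u_0,\tilde u_0\in L^1\cap L^\infty$. Then $u=U(v)$ and $\tilde u=U(\tilde v)$ satisfy*
$$\int(u-\tilde u)_+(t)\,dx\le e^{Lt}\int(u_0-\tilde u_0)_+\,dx\qquad\text{for a.e. }t.$$

The hypothesis says only that the flux has no jump at $u=0$. It cannot be dropped, even for $d=1$, by an example of Panov [16]. Theorem 1 follows from the case $U(v)=v$, $a=0$, together with the known existence result.

The integrability assumption is sharp in the $L^p$ scale.

**Theorem 3.** *For every $d\ge2$ and $p>1$ there are a continuous $F$ and a datum $u_0\in L^p\cap L^\infty(\mathbb R^d)$ for which (1.1) has two different entropy solutions.*

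### Method

Mass may escape to infinity, so we do not try to show that the flux at infinity vanishes. We show that it is *monotone*: a larger solution loses at least as much mass as a smaller one (Theorem 4). The proof has three steps.

1. We construct a stationary solution $W$ with convex level sets. Minkowski addition of its level sets preserves subsolutions (Sections 3 and 4).
2. We use this to compare a solution generated by a star-shaped set with anything above or below it (Section 5).
3. We pass to a convex cone of generalized subsolutions. After regularization, any member becomes star-shaped when we add a large multiple of a superposition of dilates of $W$. The added flux cancels in the comparison (Section 6).

The use of a stationary problem, induction on dimension, and approximation by solutions bounded below by a positive constant go back to [1]. The generalized subsolutions belong to the measure-valued, kinetic and level-set formulations [10, 14, 5]. Minkowski addition of level sets is familiar from the theory of capacities [4].

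## 2. Profiles and the flux at infinity

In Sections 2–6, $f:[0,1]\to\mathbb R^n$ is continuous with $f(0)=0$, and $B$ is the closed unit ball. Let $\varphi_R=\varphi(\cdot/R)$ be standard smooth cutoffs increasing to $1$.

Let $G$ be a bounded vector field whose divergence is bounded above by a finite measure. Then $\operatorname{div}G$ is a Radon measure of total mass
$$\int\operatorname{div}G=-\lim_{R\to\infty}\int G\cdot\nabla\varphi_R\in[-\infty,\infty).$$
This mass is $0$ if $G\in L^1$.

Suppose $G_j,G$ are such fields, $G_j\to G$ in $L^1_{loc}$, and $\operatorname{div}G_j\le\mu$ outside a fixed compact set, for a fixed finite measure $\mu$. Then
$$\limsup_j\int\operatorname{div}G_j\le\int\operatorname{div}G.\tag{2.1}$$
Indeed, $\int\operatorname{div}G_j\le-\int G_j\cdot\nabla\varphi_R+\int(1-\varphi_R)\,d\mu$ for large $R$. Let $j\to\infty$ and then $R\to\infty$.

A *profile* is a bounded Borel function $Y:\mathbb R^n\times(0,1]\to[0,\infty)$ that is nonincreasing in its second variable, the *level* $\xi$. Define the Riemann–Stieltjes integrals
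$$Q_cY(x)=\int_c^1Y(x,\xi)\,df(\xi),\qquad0\le c\le1.$$
We identify a function $u:\mathbb R^n\to[0,1]$, its level sets $E_\xi=\{u\ge\xi\}$, and the profile $1_{E_\xi}(x)$. Such profiles are called *sharp*. For them $Q_cu=f(u\vee c)-f(c)$. When $E$ is a family of sets, $\lambda E$ denotes the dilated family.

Every profile is the integral over $\theta>0$ of the sharp profiles $1_{\{Y>\theta\}}$. This gives three facts:

* $|Q_cY|\le2\|f\|_\infty Y(\cdot,c)$ for $c>0$;
* $Q_cY\to Q_0Y$ uniformly as $c\to0$;
* $Q_cY$ converges in $L^1_{loc}$ when $Y$ converges boundedly in $L^1_{loc}$ and $f$ converges uniformly.

Let $\mu\ge0$ be a Radon measure on an open set. We call $Y$ a *$\mu$-subsolution* there if $\operatorname{div}Q_cY\le\mu$ for all $c$. We call it a *$\mu$-supersolution* if $\operatorname{div}(Q_0Y-Q_cY)\ge-\mu$ for all $c$. We omit $\mu$ when it is zero. For sharp profiles these are the usual entropy inequalities for $\operatorname{div}f(u)=0$. Directly from the definitions,
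$$\text{a supersolution }Y\text{ is a }\mu_Y\text{-subsolution, where }\mu_Y:=\operatorname{div}Q_0Y\ge0.\tag{2.2}$$

**Lemma 2.1.** *Let $\psi$ be nondecreasing and 1-Lipschitz, with $\psi(0)=0$. If $\psi$ is concave, $Y\mapsto\psi(Y)$ preserves $\mu$-subsolutions. If $\psi$ is convex, it preserves $\mu$-supersolutions.*

*Proof.* By Bernstein approximation we may take $\psi$ to be a polynomial on $[0,\|Y\|_\infty]$. By mollifying in $x$, we may take $\mu$ smooth and $x\mapsto Y(x,\cdot)$ smooth with values in the Banach algebra of functions of bounded variation. Then
$$\operatorname{div}Q_c\psi(Y)=\int_c^1\psi'(Y)\,\nabla Y\cdot df.$$
Fix $x$. If $\psi$ is concave, $\psi'(Y(x,\cdot))$ is nondecreasing with values in $[0,1]$. By the second mean value theorem, the integral equals
$$\lambda\int_s^1\nabla Y\cdot df=\lambda\operatorname{div}Q_sY(x)\le\mu(x)$$
for some $\lambda\in[0,1]$ and $s\in[c,1]$.

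If $\psi$ is convex, the same theorem gives $\int_0^c\psi'(Y)\nabla Y\cdot df=\lambda\int_0^s\nabla Y\cdot df\ge-\mu(x)$. ∎

If $P\le1$ and $E$ is sharp, then $P\vee E=(P+E)\wedge1$. Hence
$$P\ \ \mu\text{-subsolution},\quad E\ \ \mu'\text{-subsolution}\quad\Longrightarrow\quad P\vee E\ \ (\mu+\mu')\text{-subsolution}.\tag{2.3}$$
In particular, the essential supremum of any family of sharp subsolutions is a subsolution.

Let $\mathcal S$ be the class of profiles $Y$ that are $\mu$-subsolutions on $\mathbb R^n$ for some *finite* $\mu$ and satisfy $Y(\cdot,\xi)\in L^1$ for every $\xi>0$. For $Y\in\mathcal S$, define the *flux at infinity*
$$M(Y)=\int\operatorname{div}Q_0Y.$$

**Theorem 4.** *If $Y^-,Y^+\in\mathcal S$ and $Y^-\le Y^+$, then $M(Y^-)\le M(Y^+)$.*

The proof occupies Sections 3–6. We first record the elementary properties of $M$.

**Lemma 2.2.** *Let $Y\in\mathcal S$.*

(a) *Each $\operatorname{div}Q_cY$ is a finite measure, of total mass $0$ if $c>0$. Moreover $M(Y)\ge0$.*

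(b) *$\mathcal S$ is a convex cone on which $M$ is additive and positively homogeneous. Both are translation invariant, and $M(Y(\cdot/\lambda,\cdot))=\lambda^{n-1}M(Y)$. Averages over bounded sets of translations and dilations stay in $\mathcal S$, and $M$ commutes with them.*

(c) *For $\theta>0$, both $Y\wedge\theta$ and $(Y-\theta)_+$ belong to $\mathcal S$. If $P,E\in\mathcal S$, with $P\le1$ and $E$ sharp, then $P\vee E,\ P\wedge E\in\mathcal S$ and*
$$M(P\vee E)+M(P\wedge E)=M(P)+M(E).\tag{2.4}$$

(d) *For $k>0$, the profile $Y|_k:=Y1_{\{\xi\le k\}}$ belongs to $\mathcal S$, and $M(Y|_k)=M(Y)$.*

*Proof.* For (a), use $Q_cY\in L^1$ for $c>0$, and apply (2.1) as $c\to0$. Part (b) follows from linearity, scaling and Fubini's theorem.

For (c), suppose a profile has $\operatorname{div}Q_0$ equal to a finite measure. Then it is a subsolution for some finite $\mu$ if and only if it is a supersolution for some finite $\mu$. Lemma 2.1 gives $Y\wedge\theta\in\mathcal S$. So $\operatorname{div}Q_0(Y-\theta)_+$ is finite, and the convex case of Lemma 2.1 gives $(Y-\theta)_+\in\mathcal S$. Now take $Y=P+E$ and $\theta=1$.

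For (d), use $Q_c(Y|_k)=Q_{c\wedge k}Y-Q_kY$ and (a). ∎

By (d), $M(Y)$ depends only on the values of $Y$ at small levels.

## 3. Polygonal fluxes and Minkowski sums

Let $n\ge2$. A nonempty closed set $K$ is an *$r$-star body* if
$$\theta K+(1-\theta)rB\subset K\qquad(0\le\theta\le1).$$
It is a *star body* if this holds for some $r>0$. The gauge (Minkowski functional) of an $r$-star body is $1/r$-Lipschitz, and its boundary is locally a Lipschitz graph. The sum of a compact star body and a compact convex set containing $0$ is a star body.

Fix a grid $0<\xi_0<\dots<\xi_m=1$ and put $p_i=f(\xi_i)$. Let $g$ equal $f$ on $[0,\xi_0]$ and interpolate the $p_i$ affinely on $[\xi_0,1]$. In this section, sub- and supersolutions refer to the flux $g$.

A *grid function* takes its values in the grid. We describe it by its level sets $E_i=\{u\ge\xi_i\}$, $i\ge1$.

Suppose the nonempty $E_i$ are star bodies. At $\mathcal H^{n-1}$-a.e. point $x\in\bigcup_i\partial E_i$ there are indices $i'<i$ such that $x\in\partial E_s$ exactly for $i'<s\le i$. These boundaries have a common outer normal $\nu$ at $x$, and $u$ jumps there from $\xi_i$ to $\xi_{i'}$. Computing $\operatorname{div}g(u\vee c)$ shows that $u$ is a subsolution in an open set if and only if
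$$p_s\cdot\nu\le p_i\cdot\nu\qquad(i'\le s\le i)\tag{3.1}$$
at a.e. such point of that set.

Define closed convex cones
$$N_i=\{\nu:\ p_s\cdot\nu\le p_i\cdot\nu\text{ for all }s\le i\}.$$
Writing $h_C$ for the support function of $C$, define closed convex sets by
$$W_{m+1}=B,\qquad W_i=\{x:\ x\cdot\nu\le h_{W_{i+1}}(\nu)\text{ for all }\nu\notin N_i\}\quad(i=m,\dots,1).$$
Thus $W_i\supset W_{i+1}$.

**Lemma 3.1.**

(a) *Every outer normal to $W_i$ at a point outside $W_{i+1}$ belongs to $N_i$. Consequently, for each $j$, the grid function with level sets $W_{i\vee j}$ is a subsolution outside $B$.*

(b) *Let $u\le\xi_l$ be a grid function that is a subsolution outside $RW_l$, with $\{u>\xi_0\}$ bounded. Then $\{u\ge\xi_i\}\subset RW_i$ up to null sets, for $1\le i\le l$.*

(c) *If $p_0,\dots,p_i$ are not collinear, then $W_i$ is bounded. The bound depends only on $n$, $\|f\|_\infty$ and any three noncollinear points among them.*

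*Proof.* (a) The functions $h_{W_i}$ and $h_{W_{i+1}}$ agree on the open set $\mathbb R^n\setminus N_i$, so their subdifferentials agree there. The subdifferential at $\nu$ is the set of points with outer normal $\nu$. This proves the first claim, and (3.1) gives the second.

(b) Take $R=1$ and use downward induction on $i$. Let $\nu\notin N_i$ and $H=\{x\cdot\nu>h_{W_{i+1}}(\nu)\}$. In $H$, the function $u$ is a subsolution and $u\le\xi_i$.

Let $s$ be the largest index in $\{0,\dots,i\}$ that maximizes $p_s\cdot\nu$. Then $s<i$. The field $G=g(u\vee\xi_s)-p_s$ has bounded support and nonpositive divergence in $H$. Testing with $(x\cdot\nu-h_{W_{i+1}}(\nu))_+$ gives $\int_HG\cdot\nu\ge0$. But in $H$ we have $G\cdot\nu<0$ where $u>\xi_s$, and $G=0$ elsewhere. Hence $u<\xi_i$ a.e. in $H$. Countably many such half-spaces cover the complement of $W_i$.

(c) By downward induction, assume $W_{i+1}$ is bounded. If $z\ne0$ were a recession direction of $W_i$, then $N_i\supset\{\nu:z\cdot\nu>0\}$. All $p_i-p_s$ with $s\le i$ would then be multiples of $z$. So $W_i$ is bounded.

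Let $v$ be the grid function with level sets $W_1,\dots,W_m$. The divergence of the compactly supported field $g(v)1_{W_i\setminus B}$ has total mass zero. By (a), it is nonpositive in $\operatorname{int}W_i\setminus B$, and its density on $\partial W_i\setminus B$ is at most $-\max_{s\le i}p_s\cdot\nu$. Therefore
$$\int_{\partial W_i}\max_{s\le i}p_s\cdot\nu\,d\mathcal H^{n-1}\le C:=2\|f\|_\infty\mathcal H^{n-1}(\partial B).$$
Since $\int_{\partial W_i}\nu=0$, it follows that $\int_{\partial W_i}(z\cdot\nu)_+\le C$ for each $z=p_s-p_{s'}$ with $s,s'\le i$.

For $z\neq0$, this integral is $|z|$ times the volume of the projection of $W_i$ onto $z^\perp$. That projection is convex and contains a unit ball, so its diameter is bounded. Two independent vectors $z$ bound $W_i$. ∎

The next lemma is the geometric core of the proof.

**Lemma 3.2 (Minkowski sums).** *Let $1\le j\le l\le m$, with $W_j$ bounded, and put $S_i=tW_{i\vee j}$ for some $t>0$. Let $u\le\xi_l$ be a grid function whose level sets $E_1,\dots,E_l$ are compact star bodies. Suppose $u$ is a subsolution outside a compact set $K\subset E_l$. Then the grid function with level sets $E_i+S_i$, $1\le i\le l$, is a subsolution outside $K+S_l$.*

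*Proof.* For $1\le b\le l$, let $u_b$ be the grid function with level sets $E_s+S_b$, $1\le s\le l$. It is the essential supremum of the translates of $u$ by points of $S_b$. Hence it is a subsolution outside $K+S_b$.

Discard an $\mathcal H^{n-1}$-null set, so that all the boundaries involved have tangent planes and (3.1) holds for each $u_b$ outside $K+S_b$.

Let $x\notin K+S_l$ be a remaining point where the new function jumps from $\xi_i$ to $\xi_{i'}$, with normal $\nu$. Write $x=e+y$ with $e\in E_i$ and $y\in S_i$. Since $e+S_i\subset E_i+S_i$, the vector $\nu$ is an outer normal to the convex set $S_i$ at $y$.

If $i<l$ and $y\notin S_{i+1}$, then $\nu\in N_i$ by Lemma 3.1(a), and (3.1) holds.

Otherwise $y\in S_b$, where $b=(i+1)\wedge l$. If $i<l$, then $x\notin E_{i+1}+S_b$, and this set contains $K+S_b$. If $i=l$, then $x\notin K+S_b$ by assumption. Moreover,
$$x\in E_s+S_b\subset E_s+S_s\qquad(i'<s\le i),$$
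so $x\in\partial(E_s+S_b)$ for these $s$. Thus $u_b$ jumps at $x$ from $\xi_i$ to a value at most $\xi_{i'}$, with normal $\nu$. Condition (3.1) for $u_b$ contains the required inequalities. ∎

**Lemma 3.3.** *Let $K\subset RB$ be an $r$-star body and let $1\le l\le m$. There is a grid function $w\le\xi_l$ with the following properties.*

(a) *Its level sets are $r$-star bodies with $K\subset E_i\subset RW_i$ for $1\le i\le l$.*

(b) *It is a subsolution outside $K$ and a supersolution on $\mathbb R^n$.*

(c) *Suppose $tW_l\subset rB$, $j\le l$, $W_j$ is bounded, and $0\le\theta<1$. Then the sets $\theta E_i+(1-\theta)tW_{i\vee j}$, $i\le l$, are contained in $E_i$ and define a subsolution outside $\theta K+(1-\theta)tW_l$.*

(d) *If $K=B$ and $l=m$, then $E_i=W_i$ whenever $W_i$ is bounded.*

*Proof.* Let $\mathcal P$ consist of the grid functions $u\le\xi_l$ that equal $\xi_l$ on $K$, equal $\xi_0$ outside a bounded set, and are subsolutions outside $K$. This class is nonempty and closed under maxima. Put $w=\operatorname{ess\,sup}\mathcal P$. It is a subsolution outside $K$.

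The homotheties $x\mapsto\theta x+(1-\theta)y$, with $0<\theta\le1$ and $y\in rB$, form a semigroup mapping $K$ into itself. For $u\in\mathcal P$, the essential supremum $u^*$ of its homothetic images therefore belongs to $\mathcal P$.

Each level set of $u^*$ is mapped into itself by the semigroup, up to null sets. By Fubini's theorem, for a.e. one of its points $x$, it contains almost all of $\operatorname{conv}(\{x\}\cup rB)$. So it agrees a.e. with a compact $r$-star body.

Thus $w$ is an increasing limit of members of $\mathcal P$ whose level sets are compact $r$-star bodies. Together with Lemma 3.1(a),(b), this proves (a) and (d).

For (c), apply Lemma 3.2 to the $\theta$-dilates of these members; if $\theta=0$, use Lemma 3.1(a). The results are subsolutions outside $\theta K+(1-\theta)tW_l\subset K$. Once raised to $\xi_l$ on $K$ they belong to $\mathcal P$, so they lie below $w$. Pass to the limit.

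It remains to show that $w$ is a supersolution. Let $T_\tau$ be Kruzhkov's semigroup for the flux $g$, which is Lipschitz on $[\xi_0,1]$. It maps $u\in\mathcal P$ to grid functions. In one dimension this is Dafermos's polygonal construction [9]. In several dimensions it follows because dimensional splitting converges in $L^1$ [8].

For $u\in\mathcal P$, let $\hat u(\tau,\cdot)=T_\tau u\vee u$ for $0<\tau<1$, and $\hat u(\tau,\cdot)=u$ for all other $\tau$. This function is continuous in $L^1_{loc}$ at $\tau=0$ and jumps down at $\tau=1$. By (2.3), it is a subsolution on $\mathbb R\times(\mathbb R^n\setminus K)$ for the space-time flux $(\xi,g(\xi))$.

The essential supremum of its time translates is a subsolution independent of $\tau$. By finite speed of propagation, this supremum belongs to $\mathcal P$. Hence $T_\tau u\le w$, and in the limit $T_\tau w\le w$, for $0<\tau<1$. The entropy inequality now gives
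$$\frac1\tau\int_0^\tau\operatorname{div}g(T_sw\wedge c)\,ds\ge\frac{w\wedge c-T_\tau w\wedge c}{\tau}\ge0.$$
Let $\tau\to0$. ∎

## 4. Passage to a continuous flux

Assume from now until the end of Lemma 6.1 that

**(H1)** for every $k>0$, the set $f([0,k])$ is not contained in a line.

**Proposition 4.1.** *There is a nested family $W=(W_\xi)_{0<\xi\le1}$ of compact convex sets containing $B$ with the following property. Let $K$ be a compact star body and let $k\in(0,1]$ be dyadic. Then there are numbers $0<t<R$ and a nested family $E=(E_\xi)_{0<\xi\le k}$ of compact star bodies such that:*

(i) *$K\subset E_\xi\subset RW_\xi$.*

(ii) *$E$ is a subsolution outside $K$. It is the $L^1_{loc}$ limit, along a sequence $\varepsilon\to0$, of sharp supersolutions $E^\varepsilon$ on $\mathbb R^n$ with $E^\varepsilon_\xi=\mathbb R^n$ for $\xi\le\varepsilon$.*

(iii) *For $0\le\theta<1$ and dyadic $\kappa\in(0,k]$, the family*
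$$A^{\theta,\kappa}_\xi=\theta E_\xi+(1-\theta)tW_{\xi\vee\kappa}\qquad(0<\xi\le k)$$
*is contained in $E$ and is a subsolution outside $\theta K+(1-\theta)tW_k\subset K$.*

*For $K=B$ and $k=1$ we may take $E=W$.*

Families indexed by $\xi\le k$ are understood to be empty for $\xi>k$.

*Proof.* For dyadic $\varepsilon$, apply Section 3 to the grid of step $2^{-q}$ on $[\varepsilon,1]$. Index the level sets of grid functions by all $\xi\in(0,1]$, and call the resulting convex sets $W^{\varepsilon,q}_\xi$.

Their gauges are 1-Lipschitz in $x$ and monotone in $\xi$. By the Helly and Arzelà–Ascoli theorems, we can let first $q\to\infty$ and then $\varepsilon\to0$ along subsequences, so that the gauges converge locally uniformly in $x$ for every $\xi$. This defines $W$.

By (H1), each interval $(0,\xi)$ contains three dyadic points with noncollinear images. Lemma 3.1(c) then shows that $W_\xi$ is bounded.

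Given $K$, choose $r,R,t$ so that $K\subset RB$ is an $r$-star body and $2tW_k\subset rB$. Apply Lemma 3.3 with $\xi_l=k$. The gauges of the resulting sets are $1/r$-Lipschitz. Along further subsequences we obtain $E^\varepsilon$ as $q\to\infty$, and then $E$ as $\varepsilon\to0$.

Convergence of gauges implies convergence of the sets in $L^1_{loc}$. When the limit set is bounded, the approximating sets lie between its dilates by $1-o(1)$ and $1+o(1)$. Hence the Minkowski sums converge too. The polygonal fluxes converge uniformly to $f$, so all the assertions follow from Lemma 3.3. ∎

All the families $W$, $E$ and $A^{\theta,\kappa}$ belong to $\mathcal S$. More generally, let $A$ be a sharp profile with bounded level sets that is independent of $x$ on a compact star body $K'$ and is a subsolution outside $K'$.

Subtract from $Q_cA$ its value on $K'$, and multiply by $\eta_\delta=1\wedge(\operatorname{dist}(\cdot,K')/\delta-1)_+$. The divergence of the product is at most $C|\nabla\eta_\delta|$, whose mass stays bounded as $\delta\to0$. A weak limit of these measures bounds $\operatorname{div}Q_cA$ for every $c$. So $A\in\mathcal S$.

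## 5. Comparison with star-shaped solutions

For a sharp $A\in\mathcal S$, consider two properties:

* $(\mathrm P_+)$: $M(P)\ge M(A)$ for all $P\in\mathcal S$ with $A\le P\le1$.
* $(\mathrm P_-)$: $M(P)\le M(A)$ for all $P\in\mathcal S$ with $P\le A$.

Both are invariant under translations and dilations. By Lemma 2.2(c),(d), they depend only on the small levels of $A$, and when applying them it suffices that $A$ and $P$ be ordered at small levels.

**Lemma 5.1.** *Every family $E$ of Proposition 4.1, in particular $W$, has $(\mathrm P_+)$.*

*Proof.* Let $P\in\mathcal S$ be a $\mu$-subsolution with $\mu$ finite and $E\le P\le1$. Put
$$G^\varepsilon=Q_0(P\vee E^\varepsilon)-Q_0E^\varepsilon.$$
By (2.2) and (2.3), $\operatorname{div}G^\varepsilon\le\mu$.

If the function corresponding to $E^\varepsilon$ has the value $s\ge\varepsilon$ at $x$, then $G^\varepsilon(x)=Q_sP(x)$. Thus $|G^\varepsilon|\le2\|f\|_\infty P(\cdot,\varepsilon)\in L^1$, and $\int\operatorname{div}G^\varepsilon=0$. Since $G^\varepsilon\to Q_0P-Q_0E$, inequality (2.1) gives $M(P)\ge M(E)$. ∎

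**Lemma 5.2.** *Let $A_j,A\in\mathcal S$ be sharp, with $A_j\to A$ in $L^1_{loc}$. Suppose the $A_j$ have $(\mathrm P_-)$ and are subsolutions outside a fixed compact set. Then $A$ has $(\mathrm P_-)$. In particular, $W$ has $(\mathrm P_-)$.*

*Proof.* Let $P\in\mathcal S$ with $P\le A$. By (2.4),
$$M(A_j\vee P)=M(P)+M(A_j)-M(A_j\wedge P)\ge M(P).$$
Since $A_j\vee P\to A$, (2.3) and (2.1) give $M(A)\ge M(P)$.

The family $(tW_{\xi\vee\kappa})_\xi$ has compact support. It has $(\mathrm P_-)$ because $M$ vanishes on compactly supported profiles. Let $\kappa\to0$, using Proposition 4.1(iii) with $K=B$, $k=1$, $\theta=0$. ∎

We now add the assumption

**(H2)** the inradius of $W_\xi$ tends to infinity as $\xi\to0$.

**Proposition 5.3.** *Under (H1) and (H2), every family $E$ of Proposition 4.1 has $(\mathrm P_-)$.*

*Proof.* Put $V=RW$ and $\sigma=t/R\in(0,1)$, and define
$$A^\theta_\xi=\theta E_\xi+(1-\theta)\sigma V_\xi\qquad(0<\xi\le k,\ 0\le\theta<1).$$
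This is the limit of $A^{\theta,\kappa}$ as $\kappa\to0$. So $A^\theta$ belongs to $\mathcal S$, is a subsolution outside $K$, and satisfies $A^\theta\subset E\subset V$. For $\theta_0<\theta$, convexity of $V_\xi$ gives
$$A^{\theta_0}_\xi=\theta A_\xi^{\theta_0/\theta}+(1-\theta)\sigma V_\xi\subset A^\theta_\xi.$$

The family $A^0$ has $(\mathrm P_-)$, and $A^\theta\to E$ as $\theta\to1$. By iteration and Lemma 5.2, it suffices to prove the following step:

> If $A^{\theta_0}$ has $(\mathrm P_-)$, then so does $A^\theta$, where $\theta=\theta_0+\gamma$ and $\gamma=(1-\theta_0)\sigma/2$.

Fix $\kappa$ and let $H=A^{\theta,\kappa}\vee A^{\theta_0}$. These profiles converge to $A^\theta$ as $\kappa\to0$. By Lemma 5.2 again, it suffices to show that $H$ has $(\mathrm P_-)$. We show that $H$ agrees with $A^{\theta_0}$ at small levels, apart from a collar of small flux.

Choose $\rho$ with $\sigma V_\kappa\subset\rho B$, and let $0<\delta<1$. By (H2), there is a point $y$ such that $y+\frac{\rho}{\gamma\delta}B\subset V_\xi$ for all small $\xi$. Put $D_\xi=(1-\delta)V_\xi+\delta y$. Then
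$$D_\xi+\tfrac\rho\gamma B\subset V_\xi\qquad\text{for small }\xi.$$
For such $\xi$, let $x\in D_\xi\cap A_\xi^{\theta,\kappa}$. Write $x=\theta e+s$ with $e\in E_\xi$ and $|s|\le\rho$. Then
$$x=(1-\gamma)\theta e+\gamma\Big(x+\frac{1-\gamma}{\gamma}s\Big)\in\theta E_\xi+\gamma V_\xi\subset\theta_0E_\xi+2\gamma V_\xi=A_\xi^{\theta_0}.$$
Therefore
$$H\wedge D=A^{\theta_0}\wedge D\qquad\text{at small levels}.\tag{5.1}$$

The family $D$ has $(\mathrm P_+)$, and $V$ has $(\mathrm P_-)$. So every $P\in\mathcal S$ with $P\le V$ satisfies
$$0\le M(P)-M(P\wedge D)=M(P\vee D)-M(D)\le M(V)-M(D)=:\eta,$$
where $\eta=(1-(1-\delta)^{n-1})M(V)$.

Now let $P\le H$. Apply this estimate to $P$, $A^{\theta_0}$ and $H$. With (5.1) and $(\mathrm P_-)$ for $A^{\theta_0}$, we get
$$\begin{aligned}M(P)&\le M(P\wedge D)+\eta\le M(A^{\theta_0})+\eta\\&\le M(A^{\theta_0}\wedge D)+2\eta=M(H\wedge D)+2\eta\le M(H)+2\eta.\end{aligned}$$
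Let $\delta\to0$. ∎

## 6. Monotonicity of the flux at infinity

**Lemma 6.1.** *Assume (H1) and (H2). Let $P,P'\in\mathcal S$ be bounded by $1$, and let $r>0$. Suppose that for every dyadic $k\in(0,1]$ there is a compact star body $K$ such that*

* *$P(\cdot,k)=0$ on the $r$-neighbourhood of $\mathbb R^n\setminus K$;*
* *$P'(\cdot,k)=1$ on the $r$-neighbourhood of $K$.*

*Then $M(P)\le M(P')$.*

*Proof.* Mollify $P$ and $P'$ in $x$ at a radius less than $r$. This does not change $M$. Both are now smooth in $x$ and are $\mu$-subsolutions for a smooth $\mu\in L^1$. For each $k$, the function $P(\cdot,k)$ is supported in $\operatorname{int}K$, and $P'(\cdot,k)=1$ near $K$.

Let $E$ be the family associated with $K$ and $k$. We show that, as $k\to0$,
$$M(P)\le M(E)+o(1),\qquad M(E)\le M(P')+o(1).$$

*First inequality.* At a point where $P(x,\cdot)\equiv0$, we have $\nabla P(x,\cdot)\equiv0$ because $P\ge0$. Hence, outside the support of $P(\cdot,k)$, the profile $P|_k=P$ is a $\mu_k$-subsolution with
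$$\mu_k=\mu\,1_{\{P(\cdot,k)=0<P(\cdot,0+)\}}.$$
By dominated convergence, $\int\mu_k\to0$.

In $\operatorname{int}K$, the profile $P|_k\vee E$ is independent of $x$. So (2.2) and (2.3) give $\operatorname{div}Q_0(P|_k\vee E)\le\mu_k+\mu_E$ on all of $\mathbb R^n$. By Proposition 5.3 and (2.4),
$$M(P)=M(P|_k)\le M(P|_k\vee E)\le M(E)+\int\mu_k.$$

*Second inequality.* Put $q(x,c)=\operatorname{div}Q_cP'(x)$. This function is continuous in $c$, and $q\le\mu$. The profile $P'|_k$ is a $\mu'_k$-subsolution with
$$\mu_k'(x)=\sup_{0\le c\le k}q(x,c)-q(x,k)\ge0.$$
Since $\int q(x,k)\,dx=0$, dominated convergence gives $\int\mu_k'\to\int q(x,0)\,dx=M(P')$.

The profile $P'|_k\vee E$ is a $\mu_k'$-subsolution outside $K$ and is independent of $x$ near $K$. By Lemma 5.1,
$$M(E)\le M(P'|_k\vee E)\le\int\mu'_k.\qquad∎$$

### Proof of Theorem 4

We use induction on $n$. By homogeneity we may assume $Y^+\le1$.

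**Step 1: (H1) fails.** This case includes $n=1$. After a rotation, $f([0,k])\subset\mathbb Re_1$ for some $k>0$.

For $Y\in\mathcal S$ we then have $Q_0(Y|_k)=\phi e_1$, where $\phi$ is a uniform limit of integrable functions $\phi_c$. Test $\partial_1\phi$ with $\varphi(x_1/R)\zeta(x_2,\dots,x_n)$, where $\zeta$ is a cutoff. The result is bounded in absolute value by
$$C_\zeta\big(\|\phi-\phi_c\|_\infty+R^{-1}\|\phi_c\|_1\big).$$
Let $R\to\infty$, then $c\to0$, then $\zeta\uparrow1$. This gives $M(Y)=0$ for all $Y\in\mathcal S$.

Assume (H1) from now on, so that $n\ge2$.

**Step 2: localization.** Let $Y\in\mathcal S$ be a $\mu$-subsolution with $\mu$ finite and $Y\le1$. The profile $Y\vee RW$ is a $(\mu+\mu_{RW})$-subsolution and is constant for $|x|<R$. By (2.4) and Lemma 5.1,
$$0\le M(Y)-M(Y\wedge RW)=M(Y\vee RW)-M(RW)\le\mu(\{|x|\ge R\}).$$
The right side tends to $0$ as $R\to\infty$. So we may assume that $Y^\pm(\cdot,\xi)$ vanish outside $RW_\xi$ for some $R$.

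**Step 3: (H2) fails.** By John's theorem, the minimal width of a convex body is at most $C(n)$ times its inradius. The $W_\xi$ are nested and contain $0$. By compactness of the sphere, they therefore all lie in one slab $\{|x\cdot e|\le C\}$ with $|e|=1$.

For $x'\in e^\perp$, put $\bar Y^\pm(x',\xi)=\int Y^\pm(x'+se,\xi)\,ds$. These are bounded, ordered profiles. Take as their flux the projection of $f$ onto $e^\perp$. Then $\operatorname{div}Q_c\bar Y^\pm$ is the push-forward of $\operatorname{div}Q_cY^\pm$.

So $\bar Y^\pm$ belong to the class $\mathcal S$ in dimension $n-1$, with $M(\bar Y^\pm)=M(Y^\pm)$. The induction hypothesis applies.

Assume (H2) from now on.

**Step 4: making the level sets star-shaped.** Replace $Y^\pm$ by
$$\int\beta(\lambda)\,(\rho*Y^\pm)(x/\lambda,\xi)\,d\lambda,$$
where $\rho$ is a mollifier supported in $B$ and $\beta\in C_c^\infty(1,2)$ is a probability density. This multiplies both values of $M$ by the same positive constant.

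After enlarging $R$, the new profiles still satisfy $Y^-\le Y^+\le1$ and vanish outside $RW_\xi$. They are smooth in $x$. For some $C\ge1$ independent of $\xi$,
$$|\nabla Y^+|\le C,\qquad|x\cdot\nabla Y^+|\le C.$$
The second bound follows by integrating by parts in $\lambda$.

Let $|x|_\xi$ be the gauge of $W_\xi$, and put
$$Z(x,\xi)=(R-|x|_\xi)_+=\int_0^R1_{\lambda W_\xi}(x)\,d\lambda.$$
Then $Z\in\mathcal S$. For $\Lambda>2C/R$, define the profiles and the number
$$T^\pm=\Lambda Z+Y^\pm,\qquad\tau=\Lambda R-2C.$$
Where $0<T^+<\tau$, we have $2C/\Lambda<|x|_\xi<R$. So, for a.e. such $x$,
$$x\cdot\nabla T^+=-\Lambda|x|_\xi+x\cdot\nabla Y^+\le-C.$$
Also $|\nabla T^+|\le\Lambda+C$. Hence $(x-y)\cdot\nabla(T^+\wedge\tau)\le0$ a.e. whenever $|y|\le C/(\Lambda+C)$. It follows that $\{T^+(\cdot,k)\ge s\}$ is a compact star body for every $k$ and every $0<s<\tau$.

**Step 5: slicing.** Let $h=\tau/J$, with $J$ a large integer, and put
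$$P_j^\pm=h^{-1}\big((T^\pm-jh)_+\wedge h\big)\in\mathcal S\qquad(0\le j<J).$$
Then
$$T^\pm=h\sum_{j<J}P_j^\pm+(T^\pm-\tau)_+.$$
For $j\ge2$, apply Lemma 6.1 with $K=\{T^+(\cdot,k)\ge(j-\frac12)h\}$ and $r=h/(2\Lambda+2C)$. Since $T^-\le T^+$, it gives
$$M(P_j^-)\le M(P_{j-2}^+).$$
The remaining terms of $T^-$ satisfy
$$P_0^-,\ P_1^-\le1_{RW_\xi},\qquad(T^--\tau)_+\le3C\cdot1_{(3C/\Lambda)W_\xi}.$$
We bound their fluxes using $(\mathrm P_-)$ for $W$. The remaining terms of $T^+$ have nonnegative flux. Therefore
$$M(Y^-)-M(Y^+)=M(T^-)-M(T^+)\le\big(2hR^{n-1}+(3C)^n\Lambda^{1-n}\big)M(W).$$
Let $J\to\infty$ and then $\Lambda\to\infty$. ∎

## 7. Proof of Theorem 2

We use the local Kato inequality
$$\partial_t(u-\tilde u)_++\operatorname{div}\big(\mathbf A(v\vee\tilde v)-\mathbf A(\tilde v)\big)\le L(u-\tilde u)_+,\tag{7.1}$$
which holds weakly on $[0,T)\times\mathbb R^d$ with initial value $(u_0-\tilde u_0)_+$. It requires only continuity of $\mathbf A$; see [7, Theorem 3.1], and [11, 3] for (1.1).

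**Step 1: integrability.** We adapt a known argument; compare [16, Proposition 2.1].

Put $z=e^{-Lt}u$. Let $\eta\in C^3$ be convex and vanish on $(-\infty,\delta]$ for some $\delta>0$. Multiply the "$+$" inequality in (1.3) by $e^{-2Lt}\eta''(e^{-Lt}U(c))$ and integrate against $dU(c)$. Since $a(v)\le Lu$ for $v\ge0$, we obtain
$$\partial_t\eta(z)+\operatorname{div}\Psi\le0,\qquad|\Psi|\le C\eta'(z),$$
with initial value $\eta(u_0)$.

First take $\eta=(\cdot-\delta)_+^p$ with $p>\max(d,3)$, and put $I(t)=\int\eta(z)\varphi_R^p\,dx$. By Hölder's inequality,
$$I(t)\le\int\eta(u_0)\,dx+CR^{d/p-1}\int_0^tI(s)^{1-1/p}\,ds.$$
Thus $I$ stays bounded as $R\to\infty$. So $\{z>2\delta\}$ has finite measure in $(0,T)\times\mathbb R^d$ for every $\delta>0$.

Consequently $\Psi\in L^1$ for every admissible $\eta$, and $\int\eta(z(t))\le\int\eta(u_0)$. Let $\eta$ increase to $(\cdot)_+$, and argue in the same way for $u_-$. This gives
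$$\|u(t)\|_1\le e^{Lt}\|u_0\|_1,$$
and likewise for $\tilde u$.

**Step 2: the sign of the flux at infinity.** Write $U^{-1}(0)=[s_-,s_+]$ and $\mathbf F=(U,\mathbf A)$. Subtracting a constant from $\mathbf A$, we may assume $\mathbf F=0$ on $[s_-,s_+]$.

Fix $\ell>\|v\|_\infty+\|\tilde v\|_\infty$ and a Lebesgue time $\tau\in(0,T)$. Define
$$f_+(\xi)=\mathbf F(s_++\ell\xi),\qquad f_-(\xi)=-\mathbf F(s_--\ell\xi),$$
$$w_+=\ell^{-1}(v-s_+)_+1_{\{0<t<\tau\}},\qquad w_-=\ell^{-1}(s_--v)_+1_{\{0<t<\tau\}}.$$
Define $\tilde w_\pm$ from $\tilde v$ in the same way.

By (1.3), $w_\pm$ is a $\mu$-subsolution on $\mathbb R^{1+d}$ for the flux $f_\pm$, with the finite measure
$$\mu=|u_0|\,\delta_{t=0}+L|u|1_{\{0<t<\tau\}}.$$
Its level sets have finite measure by Step 1. So $w_\pm$, $\tilde w_\pm$ and $w_\pm\vee\tilde w_\pm$ belong to the classes $\mathcal S$ for $f_\pm$, with $n=d+1$.

The space-time field $G=1_{\{0<t<\tau\}}(\mathbf F(v\vee\tilde v)-\mathbf F(\tilde v))$ can be written as
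$$G=\big[f_+(w_+\vee\tilde w_+)-f_+(\tilde w_+)\big]+\big[f_-(w_-\vee\tilde w_-)-f_-(w_-)\big].$$
By Theorem 4, the divergence of each bracket has nonnegative total mass. Combining this with (7.1),
$$0\le\int\operatorname{div}_{t,x}G\le\int(u_0-\tilde u_0)_+-\int(u-\tilde u)_+(\tau)+L\int_0^\tau\!\!\int(u-\tilde u)_+.$$
Gronwall's lemma proves Theorem 2, and hence Theorem 1. ∎

## 8. Proof of Theorem 3

The construction is a truncated variant of the Kruzhkov–Panov example [12, 13]. It suffices to treat $d=2$. For $d>2$, add zero flux components and multiply the solutions by the indicator of a cube in the other variables.

Choose $0<\alpha<\beta$ with $2-p<\alpha+\beta<1$, and let
$$F(u)=-\big(u_+^\alpha/\alpha,\ u_+^\beta/\beta\big).$$
In the quadrant $x,y>0$, put
$$\gamma=\beta-\alpha,\qquad b=(y/x)^{1/\gamma},\qquad\psi=xb^\beta,\qquad\tau=xb^{1-\alpha}.$$
The function $b$ is a smooth stationary solution. Since $b^{1-\alpha-\beta}=\tau/\psi$, the pair $(\psi,\tau)\in(0,\infty)^2$ is a global coordinate system. For $0\le s\le1$, direct computation gives
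$$F(sb)\cdot\nabla\log\psi=\frac{b}{\gamma\tau}(s^\alpha-s^\beta),\qquad F(sb)\cdot\nabla\tau=b\,g(s),$$
where
$$g(s)=\frac1\gamma\Big(\frac{1-\beta}\alpha s^\alpha-\frac{1-\alpha}\beta s^\beta\Big),\qquad\omega:=g(1)=\frac{1-\alpha-\beta}{\alpha\beta}>0.$$
Choose $\kappa>0$ small and $\Lambda>0$ large, so that on $[0,1]$
$$\kappa\,|g(s)-\omega s|\le(s^\alpha-s^\beta)/\gamma,\qquad g(s)-g(1)\le\Lambda(1-s).$$

**A subsolution.** Put
$$\Phi_1=-\log\psi-\kappa(\omega t-\tau)_+,\qquad\Phi_2=\tau+\Lambda t-1.$$
Let $\underline u=b$ where both are negative, and $\underline u=0$ elsewhere. This function is bounded, and its support does not meet the axes.

A jump from $b$ on $\{\Phi<0\}$ to $0$ satisfies the subsolution entropy inequalities when
$$H(s):=s\,\partial_t\Phi+b^{-1}F(sb)\cdot\nabla\Phi\le H(1)\qquad(0\le s\le1).$$
For $\Phi_2$ we have $H(s)=\Lambda s+g(s)\le H(1)$. For $\Phi_1$, using $\tau\le1$,
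$$H(s)=-\frac{s^\alpha-s^\beta}{\gamma\tau}+\kappa\,(g(s)-\omega s)1_{\{\tau<\omega t\}}\le0=H(1).$$
Thus $\underline u$ is an entropy subsolution. Its datum is $u_0=b\,1_{\{\psi>1,\ \tau<1\}}\le1$. In the coordinates $(x,b)$,
$$\int u_0^p\le\int_0^1\!\!\int_0^{b^{\alpha-1}}\gamma x\,b^{p+\gamma-1}\,dx\,db=\frac\gamma2\int_0^1b^{p+\alpha+\beta-3}\,db<\infty.$$

**A supersolution.** Let $\bar u=1$ on $\{x\le1\}\cup\{y\ge x\}$. Let $\bar u=b$ on $\{x>1,\ x^{\alpha/\beta}<y<x\}$, and $\bar u=0$ elsewhere.

Its only jumps lie on $\{\psi=1,\ x>1\}$ and $\{x=1,\ y<1\}$. At both, $F(\xi)\cdot\nu\le0$ for all intermediate states $\xi$, where $\nu$ points into $\{\bar u=0\}$. So $\bar u$ is a stationary entropy supersolution, and $\bar u\ge u_0$.

Nevertheless, for small $t>0$ we have $\underline u>0=\bar u$ on the nonempty open set
$$\{\tau<\omega t,\ \ e^{-\kappa(\omega t-\tau)}<\psi<1\}.$$

**Two solutions.** Let $u_{\pm\varepsilon}$ be the largest entropy solutions with data $u_0\pm\varepsilon$. Every entropy solution satisfies $\int(u(t)-c)_\pm\le\int(u(0)-c)_\pm$ [16, Proposition 2.1]. Hence $u_\varepsilon\ge\varepsilon$, and $\{u_{-\varepsilon}>0\}$ has finite measure in $(0,T)\times\mathbb R^2$. The set $\{\underline u>\varepsilon\}$ is bounded.

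The fluxes in the Kato inequalities for $(\underline u-u_\varepsilon)_+$ and $(u_{-\varepsilon}-\bar u)_+$ are therefore integrable. Integrating these inequalities gives
$$\underline u\le u_\varepsilon,\qquad u_{-\varepsilon}\le\bar u.$$
The monotone limits as $\varepsilon\to0$ are entropy solutions with datum $u_0$. One lies above $\underline u$ and the other lies below $\bar u$, so they differ. ∎

## References

1. B. P. Andreianov, Ph. Bénilan, S. N. Kruzhkov, *$L^1$-theory of scalar conservation law with continuous flux function*, J. Funct. Anal. 171 (2000), 15–33.
2. Ph. Bénilan, *Équations d'évolution dans un espace de Banach quelconque et applications*, Thèse d'État, Orsay, 1972.
3. Ph. Bénilan, S. N. Kruzhkov, *Conservation laws with continuous flux functions*, NoDEA 3 (1996), 395–419.
4. C. Borell, *Capacitary inequalities of the Brunn–Minkowski type*, Math. Ann. 263 (1983), 179–184.
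5. Y. Brenier, *$L^2$ formulation of multidimensional scalar conservation laws*, Arch. Ration. Mech. Anal. 193 (2009), 1–19.
6. M. Bulíček, P. Gwiazda, J. Málek, A. Świerczewska-Gwiazda, *On scalar hyperbolic conservation laws with a discontinuous flux*, Math. Models Methods Appl. Sci. 21 (2011), 89–113.
7. M. Bulíček, P. Gwiazda, A. Świerczewska-Gwiazda, *On unified theory for scalar conservation laws with fluxes and sources discontinuous with respect to the unknown*, arXiv:1606.06500.
8. M. Crandall, A. Majda, *The method of fractional steps for conservation laws*, Numer. Math. 34 (1980), 285–314.
9. C. M. Dafermos, *Polygonal approximations of solutions of the initial value problem for a conservation law*, J. Math. Anal. Appl. 38 (1972), 33–41.
10. R. J. DiPerna, *Measure-valued solutions to conservation laws*, Arch. Ration. Mech. Anal. 88 (1985), 223–270.
11. S. N. Kruzhkov, *First order quasilinear equations in several independent variables*, Math. USSR Sb. 10 (1970), 217–243.
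12. S. N. Kruzhkov, E. Yu. Panov, *First-order conservative quasilinear laws with an infinite domain of dependence on the initial data*, Soviet Math. Dokl. 42 (1991), 316–321.
13. S. N. Kruzhkov, E. Yu. Panov, *Osgood's type conditions for uniqueness of entropy solutions to Cauchy problem for quasilinear conservation laws of the first order*, Ann. Univ. Ferrara Sez. VII 40 (1994), 31–54.
14. P.-L. Lions, B. Perthame, E. Tadmor, *A kinetic formulation of multidimensional scalar conservation laws and related equations*, J. Amer. Math. Soc. 7 (1994), 169–191.
15. E. Yu. Panov, *Maximum and minimum generalized entropy solutions to the Cauchy problem for a first-order quasilinear equation*, Sb. Math. 193 (2002), 727–743.
16. E. Yu. Panov, *On entropy solutions of scalar conservation laws with discontinuous flux*, arXiv:2205.07971.
17. A. Szepessy, *An existence result for scalar conservation laws using measure valued solutions*, Comm. Partial Differential Equations 14 (1989), 1329–1350.
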